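\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Allen-Cahn Solutions with Simplicial Junction Structure at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W:\R^m\to[0,\infty)$ have $n+1$ wells, $n\geq2$, and suppose that the surface tensions between the wells are the edge lengths of a nondegenerate Euclidean simplex. We show that
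\[
\Delta U=\nabla W(U)
\]
has an entire solution $U:\R^n\to\R^m$ that minimizes energy on compact sets and whose blowdowns approach, up to rotation, the junction of $n+1$ cones dual to the simplex. For $n=3$ this is the tetrahedral junction, previously obtained only for symmetric potentials. Nothing is assumed about heteroclinic connections, and the wells may be degenerate. If $W$ vanishes to finite order, the blowdowns converge to a single limit at an algebraic rate. For $n=2$ and nondegenerate wells we obtain the optimal rate.
\end{abstract}

\section{Introduction}
Our goal is to find entire solutions $U:\R^n\to\R^m$, $n\geq 2$, of
\begin{equation}\label{PDE}
\Delta U=\nabla W(U)
\end{equation}
in which $n+1$ phases come together at a single junction. The potential $W:\R^m\to[0,\infty)$ is of class $C^2$, and for some $M>0$
\begin{equation}\label{wells}
\{W=0\}=P:=\{p_0,\dots,p_n\},\qquad p\cdot\nabla W(p)\geq0\quad\text{for }\abs p\geq M.
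\end{equation}
System \eqref{PDE} is the Euler-Lagrange equation of $E:=E_1$, where
\[
E_\e(u,\Omega)=\int_\Omega\frac\e2\abs{\nabla u}^2+\frac1\e W(u)\,dx.
\]
A \emph{minimizer} in an open set is a map whose energy cannot be lowered by a compactly supported $H^1$ perturbation. A minimizer of $E$ in $\R^n$ is called a \emph{local minimizer}. Its blowdowns $U_R(x):=U(Rx)$ minimize $E_{1/R}$.

The surface tensions are the numbers $c_{ij}:=d(p_i,p_j)$, where $d(p,p')$ is the infimum of $\int\sqrt{2W}\,ds$ over curves from $p$ to $p'$. We assume throughout that
\begin{equation}\label{simplex}
c_{ij}=\abs{q_i-q_j}\quad\text{for some affinely independent }q_0,\dots,q_n\in\R^n.
\end{equation}
For $n=2$ this is exactly the strict triangle inequality. For every $n$ it is an open condition, and it holds when all the $c_{ij}$ are equal. The \emph{simplicial junction} $u^*$ is defined by
\[
u^*=p_i\quad\text{on}\quad S_i:=\{x\in\R^n:\ q_i\cdot x>q_j\cdot x\text{ for all }j\neq i\}.
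\]
It is the triple junction if $n=2$ and the tetrahedral junction if $n=3$. We set
\[
u^*_{a,Q}(x):=u^*\big(Q^{-1}(x-a)\big),\qquad \sA:=\{u^*_{0,Q}:\ Q\in O(n)\}.
\]
For rates of convergence we will use the condition that the wells have finite order:
\begin{equation}\label{order}
W(p)\geq c\,\dist(p,P)^N\quad\text{for }\abs p\leq M,\text{ with some }c>0,\ N\geq2.
\end{equation}

Here is the main result.

\begin{thm}\label{main}
Assume \eqref{wells} and \eqref{simplex}. Then \eqref{PDE} has a bounded entire solution $U:\R^n\to\R^m$ which is a local minimizer and satisfies
\begin{equation}\label{toA}
\dist_{L^1(B_1)}(U_R,\sA)\to0\quad\text{as }R\to\infty.
\end{equation}
If \eqref{order} holds, $U$ can be chosen so that, for some $C,\beta>0$,
\begin{equation}\label{rate}
\norm{U_R-u^*}_{L^1(B_1)}\leq CR^{-\beta}\quad\text{for all }R\geq1.
\end{equation}
If $n=2$ and every $D^2W(p_i)$ is positive definite, then moreover
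\begin{equation}\label{expo}
\abs{U(x)-p_i}\leq Ce^{-c\,\dist(x,\partial S_i)}\quad\text{for }x\in S_i,
\end{equation}
so that \eqref{rate} holds with $\beta=1$.
\end{thm}

\begin{rmrk}
Condition \eqref{simplex} is what is needed for a junction of this combinatorial type to be in equilibrium. Indeed, if $\nu_{ij}$ are the unit normals of its interfaces, the balance conditions $c_{ij}\nu_{ij}+c_{jl}\nu_{jl}+c_{li}\nu_{li}=0$ say that $c_{ij}\nu_{ij}$ has the form $q_i-q_j$. Since $U$ is Lipschitz, \eqref{rate} cannot hold with $\beta>1$. We do not determine the best $\beta$ for $n\geq3$, and without \eqref{order} we do not prove that the limit in \eqref{toA} is unique.
\end{rmrk}

The rates come from a result about all bounded local minimizers. By a \emph{partition} we mean a $BV$ map $u$ with values in $P$. Its energy is
\[
E_0(u,\Omega):=\sum_{i<j}c_{ij}\,\Hn\big(\partial^*\{u=p_i\}\cap\partial^*\{u=p_j\}\cap\Omega\big).
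\]
It is a \emph{$\Lambda$-minimizer} in $\Omega$ if $E_0(u,\Omega')\leq E_0(v,\Omega')+\Lambda\norm{u-v}_{L^1}$ for all partitions $v$ with $\{u\neq v\}\Subset\Omega'\Subset\Omega$. It is \emph{minimizing} if this holds with $\Lambda=0$, and it is a \emph{cone} if it is $0$-homogeneous.

\begin{thm}\label{blowdown}
Assume \eqref{wells}--\eqref{order}, and let $U$ be a bounded local minimizer. Then for some $C,\alpha>0$,
\begin{equation}\label{equi}
\int_{B_R}\Big|W(U)-\frac12\abs{\nabla U}^2\Big|\,dx\leq CR^{n-1-\alpha}\quad\text{for }R\geq1,
\end{equation}
and every subsequential $L^1_{loc}$ limit of $U_R$ as $R\to\infty$ is a minimizing cone. If $u^*$ is one of these limits, then \eqref{rate} holds, and so does \eqref{expo} when $n=2$ and every $D^2W(p_i)$ is positive definite.
\end{thm}

Both theorems rest on the fact that the vertex of a simplicial junction survives perturbation.

\begin{thm}\label{vertex}
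Assume \eqref{simplex}. There is $\gamma>0$, and for each $\sigma>0$ there is $\delta>0$, with the following property. If $u$ is a $\Lambda$-minimizer in $B_1$ with $\Lambda\leq\delta$ and $\dist_{L^1(B_1)}(u,\sA)\leq\delta$, then there are $a\in B_\sigma$ and $Q\in O(n)$ such that
\[
\norm{u(a+r\,\cdot)-u^*_{0,Q}}_{L^1(B_1)}\leq\sigma r^\gamma\quad\text{for }0<r\leq1/4.
\]
\end{thm}

Let us compare these statements with earlier work. Junction solutions were first found for symmetric potentials, by minimizing among equivariant maps: see Bronsard, Gui and Schatzman \cite{BGS} for $n=2$, Gui and Schatzman \cite{GS} for $n=3$, and the book \cite{AFS}. For $n=m=2$ and nondegenerate wells, symmetry was removed by Sandier and Sternberg \cite{SS} and, independently, by Alikakos and Geng \cite{AG}. The main theorem of \cite{SS} is \eqref{toA} in that setting, under the further assumption that the minimizing heteroclinics are unique. Asymptotic equipartition, and its use together with the Pohozaev identity, are also due to \cite{SS} in the plane.

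Still for $n=m=2$, Geng proved uniqueness of the blowdown limit, with an algebraic rate \cite{G1}. He then obtained \eqref{expo}, along with convergence to the heteroclinics, assuming that these are unique and nondegenerate \cite{G2}. Recently Alikakos, Fusco and Geng \cite{AFG} constructed planar four-junctions, and they name three-dimensional junctions as a direction for future work. We know of no earlier construction of a junction of $n+1$ phases in $\R^n$, $n\geq3$, without symmetry. For $n=2$, what is new in Theorem \ref{main} is that $m$ is arbitrary, the wells may be degenerate, and \eqref{expo} needs no hypothesis on the heteroclinics.

For equal tensions in $\R^3$, a stronger form of Theorem \ref{vertex} follows from the work of Taylor \cite{T}. Regularity near polyhedral cones was studied further by Simon \cite{Si} and by Colombo, Edelen and Spolaor \cite{CES}, and results for immiscible fluids were announced by White \cite{W}. The method of \cite{Si,CES} needs points of sufficiently high density to be present. For us the existence of such a point is the main issue, since a classification of minimizing cones is not available. We use instead the paired calibration of Lawlor and Morgan \cite{LM}, whose defect is a tilt-excess, as in \cite{FHLS}.

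In Section \ref{entire} we construct $U$. We apply Theorem \ref{vertex} repeatedly to follow the junction of a minimizer on a large ball down to scale one, and we blow up there. An iteration with moving centers, driven by planar slicing estimates, appears in \cite{AFG}. In Section \ref{bd} we show that $U_R$ lies within $R^{-\alpha}$ of an $R^{-\alpha}$-minimizer of $E_0$, which leads to \eqref{equi} and \eqref{rate}. In Section \ref{plane} we derive \eqref{expo} from conservation of force and torque. Section \ref{part} contains the proof of Theorem \ref{vertex}, which relies only on Section \ref{prelim}.

\section{Construction of the entire solution}\label{entire}

We write $B_r(x)$ for an open ball in $\R^n$, and $B_r:=B_r(0)$. By \eqref{wells}, the radial retraction onto $\{\abs p\leq M\}$ does not increase energy, so all our maps will take values in this ball. Any bounded solution is covered by enlarging $M$.

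\subsection{Partitions and $\Gamma$-convergence}\label{prelim}

For $I\subset\{0,\dots,n\}$, let $F_I$ be the set of $x$ for which $q_i\cdot x$ is maximal exactly for $i\in I$. It is a relatively open convex cone of codimension $\abs I-1$, with normal space $V_I:=\mathrm{span}\{q_i-q_j:i,j\in I\}$. The \emph{sheets} $F_{ij}$ have unit normals $\nu_{ij}:=(q_i-q_j)/c_{ij}$. We have
\begin{equation}\label{cones}
C^{-1}\min\{1,\abs a+\abs{Q-\mathrm{Id}}\}\leq\norm{u^*_{a,Q}-u^*}_{L^1(B_1)}\leq C(\abs a+\abs{Q-\mathrm{Id}}).
\end{equation}
For the lower bound, observe that in a small ball centered on $F_{ij}$ the $L^1$ distance controls the symmetric difference of $\{x\cdot\nu_{ij}>0\}$ and $\{(x-a)\cdot Q\nu_{ij}>0\}$, and that the $\nu_{ij}$ span $\R^n$.

Given a partition $u$, let $G_i:=\{u=p_i\}$, $\Sigma_{ij}:=\partial^*G_i\cap\partial^*G_j$ and $\Sigma:=\bigcup\Sigma_{ij}$. On $\Sigma_{ij}$ let $\nu$ be the unit normal pointing into $G_i$, and let $\tau:=\nu-\nu_{ij}$. The symbol $\int_\Sigma$ means $\sum_{i<j}\int_{\Sigma_{ij}}\dots d\Hn$. Define $\Phi:=q_i$ on $G_i$. Then $D\Phi=(q_i-q_j)\otimes\nu\,\Hn$ on $\Sigma_{ij}$, so that $E_0(u,\cdot)=\abs{D\Phi}$. The \emph{excess} of $u$ is the measure
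\begin{equation}\label{mu}
\mu:=\abs{D\Phi}-\dv\Phi=\sum_{i<j}\tfrac12c_{ij}\abs\tau^2\,\Hn\llcorner\Sigma_{ij}.
\end{equation}
It is lower semicontinuous on open sets under $L^1$ convergence. It vanishes for $u^*$, which is therefore minimizing \cite{LM}. Since $e\cdot\nu_{ij}\geq0$ for $e\in\overline{S_i}$, we also have
\begin{equation}\label{mono}
\partial_e\mathbf 1_{G_i}\geq-\abs e\abs\tau\,\Hn\llcorner\Sigma\qquad\text{for }e\in\overline{S_i}.
\end{equation}

We recall some standard facts. Comparison with a constant gives
\begin{equation}\label{dens}
E_\e(u,B_r(x))\leq Cr^{n-1}
\end{equation}
if $u$ minimizes $E_\e$ in $B_{2r}(x)$ and $\e\leq r$. The same holds with $\e=0$ for $\Lambda$-minimizers when $\Lambda r\leq1$. Inner variations of a $\Lambda$-minimizer give
\begin{equation}\label{first}
\Big|\int_\Sigma c_{ij}(\dv Y-\nu\cdot\partial_\nu Y)\Big|\leq C\Lambda\int_\Sigma\abs Y
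\end{equation}
for smooth compactly supported vector fields $Y$. For a minimizing partition of $\R^n$ this yields the monotonicity formula: $r^{1-n}E_0(u,B_r)$ is nondecreasing, and it is constant only if $u$ is a cone.

\begin{lemma}\label{glue}
If $u$ minimizes $E_\e$ in a neighborhood of $\overline{B_\rho}$, $v\in H^1(B_\rho)$ and $\e\leq s<\rho$, then
\[
E_\e(u,B_{\rho-s})\leq E_\e(v,B_\rho)+\frac Cs\Big(\e E_\e(u,B_\rho)+\e E_\e(v,B_\rho)+\int_{B_\rho\setminus B_{\rho-s}}\abs{u-v}\Big).
\]
\end{lemma}
\begin{proof}
Since $W$ is Lipschitz on $\{\abs p\leq M\}$, linear interpolation from $v$ to $u$ across an annulus $A$ of width $\e$ costs at most $C(E_\e(u,A)+E_\e(v,A)+\e^{-1}\int_A\abs{u-v})$. Use the cheapest of $\lfloor s/\e\rfloor$ disjoint such annuli in $B_\rho\setminus B_{\rho-s}$.
\end{proof}

For a ball $B$, let $\sM_\delta(B)$ consist of the minimizers of $E_\e$ in $B$ with $0<\e\leq\delta$, together with the $\Lambda$-minimizers in $B$ with $\Lambda\leq\delta$.

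\begin{prop}\label{compact}
If $u_k\in\sM_{\delta_k}(B)$ and $\delta_k\to0$, then a subsequence converges in $L^1(B)$ to a minimizing partition, and the energies converge weakly as measures in $B$.
\end{prop}
\begin{proof}
By Baldo's theorem \cite{B}, on a ball, sequences with bounded energy are precompact in $L^1$, and $E_\e$ $\Gamma$-converges to $E_0$ in $L^1$ as $\e\to0$. With \eqref{dens} this provides a limit $u$, and lower semicontinuity of the energy on open sets. Take $B=B_1$, and let $w$ be a partition equal to $u$ outside $B_{\rho-s}$, $\rho<1$. Lemma \ref{glue}, applied to a recovery sequence for $w$, bounds the upper limit of the energies of $u_k$ in $B_{\rho-s}$ by $E_0(w,B_\rho)$. For $\Lambda$-minimizers the same bound follows by gluing along a suitable sphere. Letting $s\to0$ shows that $u$ is minimizing. The choice $w=u$ gives convergence of the energies.
\end{proof}

We say that a ball is \emph{of type $ij$} for a map $u$ if the mean of $\dist(u,\{p_i,p_j\})$ over the ball is at most $\kappa_0$. A ball is \emph{two-phase} if it is of type $ij$ for some $i\neq j$. The constant $\kappa_0\leq\frac18\min_{i\neq j}\abs{p_i-p_j}$ is fixed by the next lemma, a version of Leonardi's infiltration lemma \cite{L}.

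\begin{lemma}\label{elim}
If $\kappa_0$ is small, $u$ is a $\Lambda$-minimizer in a ball $B_r(x)$ of type $ij$, and $\Lambda r\leq1$, then $u\in\{p_i,p_j\}$ a.e. in $B_{r/2}(x)$.
\end{lemma}
\begin{proof}
Take $B_r(x)=B_1$. Let $G$ be the union of the other phases and $v(t):=\abs{G\cap B_t}$. The nearest point projection $\pi$ onto the segment $[q_i,q_j]$ strictly shortens every other edge of the simplex. Hence $\abs{D(\pi\circ\Phi)}(B_t)\leq\abs{D\Phi}(B_t)-c\,\mathrm{Per}(G,B_t)$. By the coarea formula, rounding $\pi\circ\Phi$ to $q_i$ or $q_j$ at a suitable threshold does not increase its variation in $B_t$. Using the result as a competitor in $B_t$, we get $\mathrm{Per}(G,B_t)\leq C(v'+v)$ for a.e. $t$. The isoperimetric inequality then gives $v^{1-1/n}\leq Cv'$, provided $v(1)$ is small. For small $\kappa_0$ this forces $v(1/2)=0$.
\end{proof}

Where only $p_i$ and $p_j$ occur, $G_i$ is a $C\Lambda$-minimizer of perimeter. Lemma \ref{elim} and De Giorgi's regularity theorem for such sets \cite[Thm.~26.3]{M} therefore give the following.

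\begin{lemma}\label{DG}
There is $\kappa_1>0$ with the following property. Let $u$ be a $\Lambda$-minimizer in $B_r(x)$ with $\Lambda r\leq\kappa_1$. Suppose that $u$ is within $\kappa_1r^n$, in $L^1(B_r(x))$, of the map equal to $p_i$ where $(y-x)\cdot\nu_{ij}>0$ and to $p_j$ elsewhere. Then in $B_{r/4}(x)$ only $G_i$ and $G_j$ occur, and they are separated by the graph of a function $f$ over $x+\nu_{ij}^\perp$ with $\abs f\leq r/100$ and
\[
\sup\abs{\nabla f}+r^{1/4}[\nabla f]_{C^{1/4}}\leq C\big(r^{1-n}\mu(B_r(x))+\Lambda r\big)^{1/2}.
\]
\end{lemma}

\subsection{Locating the junction and blowing up}

For the rest of this section and in Section \ref{bd} we take Theorem \ref{vertex} for granted. Write
\[
D(u;a,r):=\dist_{L^1(B_1)}\big(u(a+r\,\cdot),\sA\big).
\]

\begin{lemma}\label{isolated}
There is $\delta_*>0$ such that every minimizing cone $u$ with $D(u;0,1)\leq\delta_*$ belongs to $\sA$.
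\end{lemma}
\begin{proof}
By Theorem \ref{vertex}, the blow-ups of $u$ at some point $a$ converge to an element of $\sA$. A blow-up of a cone at $a$ is invariant under translations parallel to $a$, and elements of $\sA$ have no translation invariance. So $a=0$, and $u$ equals its blow-up.
\end{proof}

\begin{lemma}\label{descent}
For each $\sigma\in(0,1/4)$ there are $\delta\in(0,\sigma]$, $\theta\in(0,1/4]$ and $R_0>0$ with the following property. If $V$ minimizes $E$ in $B_R(a)$, $R\geq R_0$ and $D(V;a,R)\leq\delta$, then $D(V;a',\theta R)\leq\delta$ for some $a'\in B_{\sigma R}(a)$.
\end{lemma}
\begin{proof}
Take $\delta\leq\sigma$ from Theorem \ref{vertex}, and choose $\theta$ with $\sigma\theta^\gamma\leq\delta/2$. Suppose there were counterexamples with $R\to\infty$. Rescaled to $B_1$, they would subconverge to a minimizing partition $u$ with $D(u;0,1)\leq\delta$. Theorem \ref{vertex} gives $D(u;b,\theta)\leq\delta/2$ for some $b\in B_\sigma$, a contradiction.
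\end{proof}

\begin{prop}\label{exist}
There is a bounded local minimizer $U$ satisfying \eqref{toA}.
\end{prop}
\begin{proof}
\step1 Let $v_\e$ be a recovery sequence for $u^*$ in $B_2$, and let $u_\e$ minimize $E_\e(\cdot,B_2)$ among maps equal to $v_\e$ outside $B_1$. We claim that $u_\e\to u^*$ in $L^1$. Any subsequential limit $u$ equals $u^*$ outside $B_1$ and has $E_0(u,B_2)\leq E_0(u^*,B_2)$. Since $\dv\Phi(B_2)$ is the same for $u$ and $u^*$, the excess of $u$ vanishes. Fix $e\in F_{ij}$. By \eqref{mono}, for a.e. $x\in G_i\cap B_1$ the ray $x+te$ remains in $G_i$ until it leaves $B_2$, so it meets $S_i$. Thus $x\cdot\nu_{ij}>0$. It follows that $G_i\subset S_i$ up to null sets, which proves the claim.

\step2 Fix a small $\sigma$, take $\delta,\theta,R_0$ from Lemma \ref{descent}, and set $R_l:=\theta^{-l}R_0$. For large $k$, Step 1 provides a minimizer $V^k$ of $E$ in $B_{R_k}$ with $D(V^k;0,R_k)\leq\delta$. Starting from $a_k=0$, the lemma produces points $a_{k-1},\dots,a_0$, depending on $k$, with
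\[
D(V^k;a_l,R_l)\leq\delta,\qquad\abs{a_{l-1}-a_l}\leq\sigma R_l.
\]
Then $\abs{a_0-a_l}\leq2\sigma R_l$, and \eqref{cones} gives $D(V^k;a_0,R_l/2)\leq C\sigma$ for $0\leq l\leq k$, with $C$ independent of $\sigma$. We choose $\sigma$ so that $C\sigma\leq\delta_*$. The maps $V^k(a_0+\cdot)$ are uniformly bounded minimizers in $B_{R_k/2}$. By elliptic estimates they subconverge in $C^2_{loc}$ to a local minimizer $U$ solving \eqref{PDE}, and
\[
D(U;0,R_l/2)\leq\delta_*\quad\text{for all }l\geq0.
\]

\step3 Let $u$ be any subsequential limit of $U_R$ as $R\to\infty$. It is a minimizing partition, and for some $t>0$ it satisfies $D(u;0,t\theta^l)\leq\delta_*$ for all $l\in\mathbb Z$. As $l\to\pm\infty$, the maps $u(t\theta^l\,\cdot)$ subconverge to minimizing cones, and these lie in $\sA$ by Lemma \ref{isolated}. The monotone quantity $r^{1-n}E_0(u,B_r)$ therefore has the same limit at $0$ and at $\infty$. So $u$ is itself a cone, and $u\in\sA$ by Lemma \ref{isolated}.
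\end{proof}

\section{Blowdown analysis}\label{bd}

In this section we assume \eqref{order}, and $U$ is any bounded local minimizer.

\subsection{Most balls are two-phase}

Part (ii) of the next lemma uses the covering argument familiar from Federer's dimension reduction.

\begin{lemma}\label{cover}
There are $\delta_1,\alpha_0>0$ with the following property. Let $0<\ell\leq1$, and let $u$ be either a minimizer of $E_\e$ in $B_2$ with $\e\leq\delta_1\ell$, or a $\delta_1$-minimizer in $B_2$.

(i) If $B_r(x)\subset B_2$ is of type $ij$ and $r\leq1$, then so is $B_t(y)$ for $y\in B_{r/4}(x)$ and $\ell\leq t\leq r/4$.

(ii) The set $Z$ of $x\in B_1$ such that $B_\ell(x)$ is not two-phase can be covered by $C\ell^{1-n+\alpha_0}$ balls of radius $\ell$.
\end{lemma}
\begin{proof}
The rescalings $u(x+r\,\cdot)$ with $\ell\leq r\leq1$ belong to $\sM_{\delta_1}$. If $v\in\sM_{\delta_1}(B_1)$ and $B_1$ is of type $ij$, then by Proposition \ref{compact} and Lemma \ref{elim} the integral $\int_{B_{1/2}}\dist(v,\{p_i,p_j\})$ is as small as we please when $\delta_1$ is small. This gives (i) for $t\in[r/16,r/4]$. Iterating at the center $y$ gives the rest of (i).

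For (ii), we claim that for small $\theta_0$ and $\delta_1$, every $v\in\sM_{\delta_1}(B_2)$ admits finitely many balls $B_{r_a}(x_a)$ with
\[
x_a\in\overline{B_1},\qquad\theta_0\leq r_a\leq\tfrac12,\qquad\sum_ar_a^{n-1}\leq\tfrac12,
\]
such that each point of $\overline{B_1}$ outside them lies in $B_{t/4}(y)$ for some two-phase ball $B_t(y)\subset B_2$ with $\theta_0\leq t\leq1$. Otherwise, take counterexamples with $\theta_0=\delta_1=1/k$, converging to a minimizing partition. At $\Hn$-a.e. point, some two of its phases together have density one \cite[Thm.~4.17]{AFP}. By Lemma \ref{elim}, the compact set of points of $\overline{B_1}$ with three or more phases in every neighborhood is thus $\Hn$-null. Cover it by finitely many balls with $\sum r_a^{n-1}\leq1/2$ and $r_a\leq 1/2$. Cover the rest of $\overline{B_1}$ by finitely many $B_{t/4}(y)$ such that $B_t(y)$ contains at most two phases. These balls work for all large $k$, a contradiction.

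Choose $\alpha_0\in(0,1)$ with $\theta_0^{-\alpha_0}\leq2$, so that $\sum r_a^{n-1-\alpha_0}\leq1$. Starting from $B_1$, repeatedly replace each ball of radius at least $4\ell/\theta_0$ by the balls given by the rescaled claim. The doubled balls stay in $B_2$, the sum of the powers $r^{n-1-\alpha_0}$ stays at most $1$, and by (i) the set $Z$ stays covered. The process ends with radii comparable to $\ell$, which proves (ii).
\end{proof}

\subsection{Quantitative $\Gamma$-convergence and equipartition of energy}

In this subsection $u=U_R$ and $\e=1/R$ is small. Each of the next two lemmas remains true if $\alpha$ is decreased.

\begin{lemma}[Lower bound]\label{lower}
There is $\alpha>0$ such that for each $\rho\in[1,2]$ there is a partition $w$ with
\[
\norm{u-w}_{L^1(B_2)}\leq\e^\alpha,\qquad E_0(w,B_\rho)\leq\int_{B_{\rho+\e^\alpha}}\sqrt{2W(u)}\abs{\nabla u}+\e^\alpha.
\]
\end{lemma}
\begin{proof}
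Let $r:=\e/\delta_1$. Let $f(x)$ be the maximum of $\dist(u(x),\{p_i,p_j\})$ over the pairs for which $B_r(x)$ is of type $ij$, with $f(x)=0$ if there is no such pair. We first show that
\begin{equation}\label{fsmall}
\int_{B_3}f\leq C\e^{1/N}.
\end{equation}
Put $d_0:=\min_{k\neq l}\abs{p_k-p_l}$ and fix a pair $ij$. Let $\psi\geq0$ be a smooth function equal to $1$ within $d_0/4$ of the other wells, and to $0$ at distance at least $d_0/2$ from them. For $\abs p\leq M$ we have
\[
\dist(p,\{p_i,p_j\})\leq C\dist(p,P)+C\psi(p),\qquad\abs{\nabla\psi(p)}\leq C\sqrt{W(p)}.
\]
The function $\psi(u)$ vanishes on at least half of any ball $B_r(x)$ of type $ij$, so Poincar\'e's inequality gives $\int_{B_r(x)}\psi(u)\leq CrE_\e(u,B_r(x))$. Sum this over a cover with bounded overlap and use \eqref{dens}. Since also $\int_{B_3}\dist(u,P)\leq C\e^{1/N}$ by \eqref{order}, we obtain \eqref{fsmall}.

Take a grid of cubes of side $\ell:=\e^{1/(2N)}$, translated so that the integral of $f$ over the faces in $B_3$ is at most $C\e^{1/N}/\ell=C\ell$. Consider the cubes meeting $B_2$. Assign to a cube a type $ij$ if the concentric ball of radius $4n\ell$ has that type. By Lemma \ref{cover}(i), $\dist(u,\{p_i,p_j\})\leq f$ on such a closed cube. By Lemma \ref{cover}(ii), at most $C\ell^{1-n+\alpha_0}$ cubes have no type. On these we set $w=p_0$; their faces cost at most $C\ell^{\alpha_0}$.

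On a cube $K$ of type $ij$, pick $t\in(0,c_{ij})$ uniformly at random. Set $w=p_i$ where $d(p_i,u)<t$, and $w=p_j$ elsewhere. By the coarea formula, the expected energy of $w$ in the interior of $K$ is at most
\[
\int_K\abs{\nabla d(p_i,u)}\leq\int_K\sqrt{2W(u)}\abs{\nabla u}.
\]
As $d(p_i,\cdot)$ is Lipschitz on bounded sets, the expectation of $\abs{w-u}$ is at most $Cf$ in $K$, and the same holds for the inner trace on $\partial K$. So the faces between cubes that have a type cost at most $C\ell$ in expectation. Altogether, the expectation of $E_0(w,B_\rho)+\ell^{-1/2}\norm{u-w}_{L^1(B_2)}$ is at most
\[
\int_{B_{\rho+n\ell}}\sqrt{2W(u)}\abs{\nabla u}+C(\ell^{\alpha_0}+\ell^{1/2}),
\]
which is bounded by \eqref{dens}. Any choice of thresholds not exceeding this expectation will do.
\end{proof}

\begin{lemma}[Upper bound]\label{upper}
There is $\alpha>0$ with the following property. If $\rho\in[1,2]$, $w$ is a partition with $E_0(w,B_\rho)\leq C_0$, and $\e$ is small in terms of $C_0$, then there is a Lipschitz map $v$ with
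\[
\norm{v-w}_{L^1(B_{\rho-\e^\alpha})}\leq\e^\alpha,\qquad E_\e(v,B_{\rho-\e^\alpha})\leq E_0(w,B_\rho)+\e^\alpha.
\]
\end{lemma}
\begin{proof}
Let $L:=\e^{-b}$, where $b>0$ is so small that $(1-2b)(1+\alpha_0)>1$, and let $\ell:=L\e$.

\step1 There are uniformly Lipschitz curves $\zeta_{ij}(t)=\zeta_{ji}(-t)$, equal to $p_i$ for $t\geq L$ and to $p_j$ for $t\leq-L$, with
\begin{equation}\label{profile}
\int_\R\tfrac12|\zeta_{ij}'|^2+W(\zeta_{ij})\,dt\leq c_{ij}+CL^{-1/N}.
\end{equation}
Indeed, for small $s$ take a curve from $p_j$ to $p_i$ of $d$-length at most $c_{ij}+s$. By the strict triangle inequality it stays at distance at least $s$ from the other wells. Keep an arc that joins the spheres of radius $s$ about $p_j$ and $p_i$ without entering them, and run through it with speed $\sqrt{2W}$. By \eqref{order} this takes time at most $Cs^{-N}$. Join its ends to the wells linearly in unit time, at cost $Cs$, and choose $s=CL^{-1/N}$.

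\step2 We regularize $w$ by penalization, in the manner of Ekeland's principle. Let $\tilde w$ minimize $E_0(\cdot,B_\rho)+L\norm{\cdot-w}_{L^1(B_\rho)}$. Then $\tilde w$ is an $L$-minimizer, $E_0(\tilde w,B_\rho)\leq E_0(w,B_\rho)$, and $\norm{\tilde w-w}_{L^1}\leq C_0/L$. Put $B':=B_{\rho-2\delta_1/L}$, and let $Z$ be the set of $x\in B'$ such that $B_{4\ell}(x)$ is not two-phase for $\tilde w$. Lemma \ref{cover}(ii), applied on balls of radius $\delta_1/L$, gives
\[
\abs Z\leq C(L\ell)^{1+\alpha_0}.
\]

Let $G_i$ be the phases of $\tilde w$, each replaced by the support of its characteristic function. Set $y_i(x):=\min\{L,\dist(x,G_i)/\e\}$. On the set
\[
\bigcup_{i<j}\big\{y\in[0,L]^{n+1}:\ \min\{y_i,y_j\}=0,\ y_l=L\text{ for }l\neq i,j\big\}
\]
define $\Gamma(y):=\zeta_{ij}(y_j-y_i)$. This set is a dilate of a fixed connected union of edges of the unit cube, and the definitions agree at common vertices. So $\Gamma$ is Lipschitz uniformly in $L$, and it has a uniformly Lipschitz extension to $\R^{n+1}$ with $\abs\Gamma\leq M$. Put $v(x):=\Gamma(y(x))$. Then $\abs{\nabla v}\leq C/\e$, so $E_\e(v,Z)\leq C\abs Z/\e$.

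\step3 If $x\in B'\setminus Z$, then by Lemma \ref{elim} the ball $B_{2\ell}(x)$ contains at most two phases, say $G_i$ and $G_j$. Near $x$ we have $v=\zeta_{ij}(t/\e)$, where $t$ is the signed distance to $\partial G_i$. If $0<\abs{t(x)}<\ell$, then $x=z+t\nu(z)$ for a nearest point $z\in\partial G_i$. A tangent cone at $z$ lies in a half-space, hence is flat. So near $z$ the interface is a $C^1$ hypersurface with mean curvature bounded by $CL$, and it is therefore of class $W^{2,p}$ for all $p<\infty$. In particular the area formula applies to $(z,t)\mapsto z+t\nu(z)$.

For a.e. pair $(z,t)$ such that $z$ is a nearest point to $z+t\nu(z)$, the principal curvatures $k_a$ satisfy $1-tk_a\geq0$. The Jacobian there is $\prod_a(1-tk_a)\leq e^{CL\ell}$. Using \eqref{profile} we conclude that
\begin{align*}
E_\e(v,B')&\leq e^{CL\ell}(1+CL^{-1/N})E_0(\tilde w,B_\rho)+C(L\ell)^{1+\alpha_0}/\e,\\
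\norm{v-\tilde w}_{L^1(B')}&\leq C\ell+C\abs Z.
\end{align*}
By the choice of $b$, all the errors are positive powers of $\e$.
\end{proof}

\begin{prop}\label{approx}
There is $\alpha\in(0,1)$ such that \eqref{equi} holds and such that, for all large $R$, there is an $R^{-\alpha}$-minimizer $w_R$ in $B_1$ with $\norm{U_R-w_R}_{L^1(B_1)}\leq R^{-\alpha}$.
\end{prop}
\begin{proof}
Take $\alpha<1$ valid for both lemmas and put $s:=\e^{\alpha/2}$. By \eqref{dens} there is $\rho\in[3/2,2]$ with $E_\e(u,B_{\rho+s}\setminus B_{\rho-2s})\leq Cs$. Let $w$ be given by Lemma \ref{lower}. Let $w'$ be any partition equal to $w$ outside $B_1$ with $E_0(w',B_\rho)\leq E_0(w,B_\rho)$. Applying Lemma \ref{upper} to $w'$, and then Lemma \ref{glue} in $B_{\rho-s}$, we find
\begin{equation}\label{chain}
E_0(w,B_\rho)-s\leq\int_{B_{\rho+s}}\sqrt{2W(u)}\abs{\nabla u}\leq E_\e(u,B_{\rho+s})\leq E_0(w',B_\rho)+Cs.
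\end{equation}
With $w'=w$ this gives $\int_{B_1}\big(\sqrt{W(u)/\e}-\sqrt{\e/2}\abs{\nabla u}\big)^2\leq Cs$. The Cauchy-Schwarz inequality and \eqref{dens} turn this into \eqref{equi}, with a smaller $\alpha$.

Next let $w_R$ minimize $E_0(\cdot,B_\rho)+s^{1/2}\norm{\cdot-w}_{L^1}$ among partitions equal to $w$ outside $B_1$. It is an $s^{1/2}$-minimizer in $B_1$, and \eqref{chain} with $w'=w_R$ gives $\norm{w_R-w}_{L^1}\leq Cs^{1/2}$. It remains to decrease $\alpha$.
\end{proof}

\subsection{Convergence of the blowdowns to a single cone}

\begin{proof}[Proof of Theorem \ref{blowdown}, except for \eqref{expo}]
The stress-energy tensor
\begin{equation}\label{T}
T:=\big(\tfrac12\abs{\nabla U}^2+W(U)\big)\mathrm{Id}-\nabla U^T\nabla U
\end{equation}
is divergence free. Integrating $\dv(Tx)$ over $B_R$ and using \eqref{equi}, we get
\[
\frac d{dR}\frac{E(U,B_R)}{R^{n-1}}=\frac1{R^{n-1}}\int_{\partial B_R}\abs{\partial_rU}^2+\frac1{R^n}\int_{B_R}\Big(W(U)-\frac12\abs{\nabla U}^2\Big)\geq-CR^{-1-\alpha}.
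\]
So the bounded function $R^{1-n}E(U,B_R)$ has a limit. By Proposition \ref{compact}, every limit of blowdowns is a minimizing partition with constant density ratio, hence a cone.

Suppose that $u^*$ is one of the limits. The set of limits is connected in $L^1(B_1)$, being the limit set of a precompact continuous curve. By Lemma \ref{isolated} it is contained in $\sA$. Thus $D(R):=D(U;0,R)\to0$.

Fix a small $\sigma\leq1/16$. For large $R$, Theorem \ref{vertex} applies to $w_R$ and provides $a\in B_\sigma$ and $Q$ with
\begin{equation}\label{twoscale}
\norm{U_R(a+r\,\cdot)-u^*_{0,Q}}_{L^1(B_1)}\leq\sigma r^\gamma+r^{-n}R^{-\alpha}\quad\text{for }0<r\leq1/4.
\end{equation}
Put $t:=R^{-\alpha/(2n)}$. We claim that $\abs a\leq t$. If not, take $r=4\abs a$ in \eqref{twoscale}. Then in $L^1(B_1)$ the map $U_{rR/2}$ is within $C\sigma+o(1)$ of a junction whose vertex lies on $\partial B_{1/2}$. It is also within $D(rR/2)=o(1)$ of $\sA$. For small $\sigma$ this contradicts \eqref{cones}.

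Now $r=t^{1/2}$ in \eqref{twoscale} gives
\[
D(t^{1/2}R/2)\leq C\big(t^{\gamma/2}+t^{-n/2}R^{-\alpha}+t^{1/2}\big).
\]
Hence $D(R)\leq CR^{-\beta}$ for some $\beta>0$ and all $R\geq1$. Since elements of $\sA$ are homogeneous, best approximations in $\sA$ to $U_R$ and to $U_{R'}$ differ by at most $CR^{-\beta}$ when $R\leq R'\leq2R$. Summing over dyadic scales, as in \cite{G1}, we see that they converge at rate $R^{-\beta}$. The limit must be $u^*$, and \eqref{rate} follows.
\end{proof}

\section{The optimal rate in the plane}\label{plane}

Let $n=2$, let the wells be nondegenerate, and let $U$ be a bounded local minimizer with $U_R\to u^*$. We prove \eqref{expo}. This completes the proof of Theorem \ref{blowdown}. Theorem \ref{main} then follows by composing the solution of Proposition \ref{exist} with an orthogonal map.

Fix a small $b>0$ such that $(p-p_i)\cdot\nabla W(p)\geq c\abs{p-p_i}^2$ for $\abs{p-p_i}\leq b$, and let $\sI:=\{\dist(U,P)\geq b\}$. Where $\abs{U-p_i}<b$ we have $\Delta\abs{U-p_i}^2\geq c\abs{U-p_i}^2$. The maximum principle and gradient estimates give
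\begin{equation}\label{decay}
\dist(U(x),P)+\abs{\nabla U(x)}\leq Ce^{-c\,\dist(x,\sI)}.
\end{equation}
We also need the clearing-out property that follows from the density estimate of Alikakos and Fusco \cite{AF}, \cite[Ch.~5]{AFS}: if $r_k\to\infty$ and $U(x_k+r_k\,\cdot)\to p_i$ in $L^1$ on an open set, then the convergence is locally uniform there.

In particular, the directions of distant points of $\sI$ approach those of the three rays $F_{ij}$, and the tensor \eqref{T} decays exponentially in closed subsectors of each $S_i$. By \eqref{decay} it suffices to show that $\sI$ stays within a bounded distance of the rays. Choose coordinates in which $F_{01}$ is the positive $x_1$-axis, with $S_0$ above it. Fix $\kappa>0$ with $B_{4\kappa}(e_1)\subset S_0\cup F_{01}\cup S_1$. We show that $x_2$ is bounded on $\sI':=\sI\cap\{\abs{x_2}<\kappa x_1\}$. This set is unbounded, because $U$ is continuous.

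\step1 \emph{There is $K$ such that for $x\in\sI'$ and $K\leq r\leq\kappa\abs x$ there is a unit vector $\nu(x,r)$ with}
\begin{equation}\label{flat}
\begin{aligned}
\abs{U-p_0}<b&\quad\text{on }\{y\in B_{3r}(x):(y-x)\cdot\nu>r/10\},\\
\abs{U-p_1}<b&\quad\text{on }\{y\in B_{3r}(x):(y-x)\cdot\nu<-r/10\}.
\end{aligned}
\end{equation}
Suppose this fails along $x_k$ and $r_k\to\infty$. If $r_k/\abs{x_k}$ stays away from zero, then \eqref{flat} holds for large $k$ with $\nu=e_2$, by clearing out. So we may assume $r_k/\abs{x_k}\to0$. For large $k$ the ball $B_{\kappa\abs{x_k}}(x_k)$ is of type $01$. By Lemma \ref{cover}(i), so is $B_{tr_k}(x_k)$ for each fixed $t$. By Lemma \ref{elim}, $U(x_k+r_k\,\cdot)$ then subconverges to a minimizing partition of $\R^2$ with values in $\{p_0,p_1\}$. The limit is not constant near $0$, since $x_k\in\sI$. Its interface is therefore a line through $0$, and clearing out gives \eqref{flat}, a contradiction.

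\step2 Let $x\in\sI'$ be large. Put $r_l:=2^{-l}\kappa\abs x$ for $0\leq l\leq L$, where $r_L\in[K,2K)$. Put $\nu_l:=\nu(x,r_l)$, with $\nu_0=e_2$. Testing \eqref{flat} at $x+r_l(\nu_l-\nu_{l+1})/\abs{\nu_l-\nu_{l+1}}$ shows that $\abs{\nu_l-\nu_{l+1}}\leq1/5$. Let $\mathcal C_x$ be the polygonal path through
\[
x-r_0\nu_0,\ \dots,\ x-r_L\nu_L,\ x+r_L\nu_L,\ \dots,\ x+r_0\nu_0,
\]
continued to infinity at both ends along rays through the origin. By \eqref{flat}, the segments from $x\pm r_l\nu_l$ to $x\pm r_{l+1}\nu_{l+1}$ are at distance at least $r_l/4$ from $\sI$. So \eqref{decay} gives
\begin{equation}\label{moment}
\int_{\mathcal C_x}\abs{y-x}\abs{T(y)}\,ds\leq C,\quad\text{with $C$ independent of }x.
\end{equation}

\step3 We now use conservation laws of the kind found in \cite{Gui}. Let $\mathcal C$ be a path with unit normal $\mathbf n$ that comes from infinity along a ray in $S_1$ and leaves along a ray in $S_0$. Since $T$ is symmetric and divergence free, and decays exponentially inside the sectors, the force and torque
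\[
\mathbf f:=\int_{\mathcal C}T\mathbf n\,ds,\qquad\mathbf t:=\int_{\mathcal C}y\wedge T\mathbf n\,ds
\]
do not depend on $\mathcal C$. Taking $\mathcal C=\mathcal C_x$ and using \eqref{moment}, we find that $\abs{x\wedge\mathbf f-\mathbf t}\leq C$ on $\sI'$.

Take instead the segment $J_s:=\{s\}\times[-\kappa s,\kappa s]$, continued radially. As $s\to\infty$,
\begin{align*}
\mathbf f_1&=\int_{J_s}\Big(W(U)+\tfrac12\abs{\partial_2U}^2-\tfrac12\abs{\partial_1U}^2\Big)+o(1)\\
&\geq2c_{01}-\int_{J_s}\Big(W(U)+\tfrac12\abs{\nabla U}^2\Big)-o(1).
\end{align*}
By Proposition \ref{compact}, the mean of the last integral over $s\in[R,2R]$ tends to $c_{01}$. Hence $\mathbf f_1\geq c_{01}>0$. Since $x\wedge\mathbf f$ is bounded on $\sI'$ and $x/\abs x\to e_1$ there, $\mathbf f_2=0$. Therefore $x_2\mathbf f_1$ is bounded on $\sI'$, as required.\qed

\section{The partitioning problem: Linearization and excess decay}\label{part}

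\subsection{Jacobi fields}

For the sake of an induction, in this subsection $q_0,\dots,q_k$ are any affinely independent points of $\R^n$, $1\leq k\leq n$, and $c_{ij}$, $F_I$, $V_I$ are defined from them as before. Let $F$ be the union of the sheets. Near a point of $F_I$, it coincides with the cone defined by the points $q_i$, $i\in I$. We call $F_{\{0,\dots,k\}}$ the \emph{spine}, and the $F_I$ with $\abs I\geq4$ the \emph{deep strata}. Derivatives are tangential, and
\[
\int_F\ :=\ \sum_{i<j}c_{ij}^{-1}\int_{F_{ij}}\dots d\Hn.
\]
A \emph{field} on a ball $B$ is a family $g_{ij}=-g_{ji}\in H^1(F_{ij}\cap B)$ whose traces satisfy
\begin{equation}\label{cocycle}
g_{ij}+g_{jl}+g_{li}=0\quad\text{on }F_{ijl}.
\end{equation}
Fields on other open sets are defined locally. A field $g$ is a \emph{Jacobi field} if $\int_F\nabla g\cdot\nabla\phi=0$ for all compactly supported fields $\phi$.

Near a point of $F_{ijl}$ we use coordinates $(y,t)$ on each of the three sheets, with $y\in F_{ijl}$ and $t>0$ the distance to $F_{ijl}$. The inward conormals $t_{ij},t_{jl},t_{li}$ are the outer unit normals to the sides of the triangle $q_iq_jq_l$. Hence
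\begin{equation}\label{balance}
c_{ij}t_{ij}+c_{jl}t_{jl}+c_{li}t_{li}=0.
\end{equation}
The deep strata have codimension at least two in the sheets. Logarithmic cutoffs, and Hardy's inequality with weight $(r\log r)^{-2}$, therefore give Lipschitz functions $0\leq\chi_\delta\leq1$ that vanish near the deep strata and tend to $1$ elsewhere, with
\begin{equation}\label{capacity}
\int_{F_{ij}}\abs{\nabla\chi_\delta}^2f^2\to0\quad\text{for all }f\in H^1(F_{ij})\text{ with bounded support.}
\end{equation}
For $n\geq3$ the origin can be cut off in the same way.

\begin{lemma}\label{jacobi}
(i) To verify that a field is a Jacobi field, it suffices to use $\phi_{ij}=(q_i-q_j)\cdot Y$ with $Y\in C_c^\infty(B;\R^n)$.

(ii) A Jacobi field is harmonic on each sheet and smooth up to each $F_{ijl}$, where
\begin{equation}\label{neumann}
\partial_tg_{ij}/c_{ij}=\partial_tg_{jl}/c_{jl}=\partial_tg_{li}/c_{li}=:\omega.
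\end{equation}
For Lipschitz $\zeta$ with compact support disjoint from the deep strata,
\begin{equation}\label{bochner}
\int_F\zeta\abs{D^2g}^2=-\int_F\nabla\zeta\cdot D^2g\,\nabla g.
\end{equation}
\end{lemma}
\begin{proof}
By affine independence, the fields in (i) are those of the form $f_i-f_j$ with $f_i\in C_c^\infty$. Mollification allows Lipschitz $f_i$. By \eqref{capacity} and a partition of unity, we need only reach fields $\phi$ supported near a point of a sheet, which is clear, or near a point of some $F_{ijl}$. In the second case, $(\phi_{ij},\phi_{jl},\phi_{li})$ is in the coordinates $(y,t)$ a sum
\[
(\psi_1,-\psi_1,0)+(0,\psi_2,-\psi_2)+(0,0,\psi_3),
\]
where $\psi_3$ has zero trace. Approximate the $\psi$'s by smooth functions, with $\psi_3$ vanishing near $t=0$. Each term then has the form $f_a-f_b$ with a single nonzero Lipschitz $f$. This proves (i).

The same test fields show that $g_{ij}/c_{ij}-g_{jl}/c_{jl}$ and $g_{jl}/c_{jl}-g_{li}/c_{li}$ are harmonic with zero Neumann data. The sum $g_{ij}+g_{jl}+g_{li}$ is harmonic with zero Dirichlet data. These three functions determine $g$, so reflection gives smoothness and \eqref{neumann}. Summing over the three sheets at $t=0$,
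\[
\sum\frac{\partial_t\abs{\nabla g_{ij}}^2}{2c_{ij}}=\nabla_y\omega\cdot\nabla_y\sum g_{ij}-\omega\,\Delta_y\sum g_{ij}=0.
\]
So there is no boundary term when $\frac12\Delta\abs{\nabla g}^2=\abs{D^2g}^2$ is integrated against $\zeta$.
\end{proof}

\begin{prop}\label{linear}
Let $k=n$. There is $\gamma_0>0$ such that for each Jacobi field $g$ on $B_1$ there is an antisymmetric matrix $A$ with
\[
\int_{F\cap B_r}\abs{\nabla g_{ij}-A(q_i-q_j)}^2\leq r^{n-1+2\gamma_0}\int_{F\cap B_1}\abs{\nabla g}^2\quad\text{for }0<r\leq1.
\]
\end{prop}
\begin{proof}
\step1 Suppose first that each $\nabla g_{ij}$ is a constant vector $v_{ij}$. The components of $v_{ij},v_{jl},v_{li}$ along $F_{ijl}$ sum to zero by \eqref{cocycle}. Their components in $V_{ijl}$ sum to zero by \eqref{neumann} and \eqref{balance}. Hence $v_{ij}=A(q_i-q_j)$ for some matrix $A$. Since $v_{ij}\perp q_i-q_j$ for all pairs, polarization shows that $A$ is antisymmetric. This settles $n=2$, where $g$ is affine on each ray.

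\step2 Let $n\geq3$ and $1\leq k\leq n$. The Dirichlet form on fields on $F\cap\partial B_1$ has discrete spectrum. Let $\phi_a$ be an orthonormal basis of eigenfields, and write the eigenvalues as $\gamma_a(\gamma_a+n-3)$ with $\gamma_a\geq0$. Then each $r^{\gamma_a}\phi_a$ is a Jacobi field. If $g$ is a Jacobi field on $B_1$, testing with $\zeta(r)\phi_a$ gives an Euler equation for its $a$th coefficient. Finite energy excludes the singular solution. Thus
\begin{equation}\label{expand}
g=\sum_ab_ar^{\gamma_a}\phi_a,\qquad\int_{F\cap B_r}\abs{\nabla g}^2=\sum_ab_a^2\gamma_a\,r^{n-1+2(\gamma_a-1)}.
\end{equation}
We prove by induction on $k$ that no $\gamma_a$ lies in $(0,1)$, and that Jacobi fields satisfy
\begin{equation}\label{lip}
\sup_{F\cap B_{1/4}}\abs{\nabla g}^2\leq C\int_{F\cap B_1}\abs{\nabla g}^2.
\end{equation}
For $k\leq2$, the reflection argument above gives \eqref{lip}, and this excludes such exponents. Let $k\geq3$, and assume the claims for smaller $k$.

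Suppose that $g\neq0$ is a Jacobi field, homogeneous of degree $s\in(0,1)$. Caccioppoli's inequality, applied to difference quotients, shows that derivatives of $g$ along the spine are Jacobi fields. They have negative degree, so they vanish by \eqref{expand}. We may therefore divide out the spine and assume $n=k$. Steps 3 and 4 rule this out.

\step3 Let $n=k=3$. Then $\overline F\cap\partial B_1$ is a graph with four vertices and six great circle arcs, each shorter than $\pi$. Orient the arc in $F_{ij}$ by $x\times\nu_{ij}$. On it $g_{ij}''=-s^2g_{ij}$, and $w:=g_{ij}'/c_{ij}$ does not depend on the order of $i$ and $j$. At the vertex in $F_{ijl}$, the tangents of the arcs $ij$, $jl$, $li$ equal $t_{ij},t_{jl},t_{li}$ up to a common sign. So $w$ is continuous by \eqref{neumann}, and $\sum c_{ij}\partial_tw=0$ at each vertex by \eqref{cocycle}.

Thus $w\neq0$ is an eigenfunction, with eigenvalue $s^2$, of the form $\sum c_{ij}\int(f')^2$ relative to $\sum c_{ij}\int f^2$ on continuous functions on the graph. Constants have eigenvalue $0$, and linear functions have eigenvalue $1$ by \eqref{balance}. Together they span a five-dimensional space on which
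\[
\sum c_{ij}\int\big((f')^2-f^2\big)\leq0.
\]
Some $f\neq0$ in this space vanishes at all four vertices. This contradicts Wirtinger's inequality on arcs shorter than $\pi$. (This is the quantum graph that Shenfeld and van Handel \cite{SvH} associate with a polytope, and its spectral gap is an instance of Minkowski's quadratic inequality.)

\step4 Let $n=k\geq4$, and allow $s\in(0,1]$. By the inductive hypothesis, $\nabla g$ is locally bounded away from $0$. Let $\zeta\in C_c^\infty(\R^n\setminus\{0\})$. From \eqref{bochner} we get
\[
\int_F(\zeta\chi_\delta)^2\abs{D^2g}^2\leq4\int_F\abs{\nabla(\zeta\chi_\delta)}^2\abs{\nabla g}^2.
\]
By \eqref{capacity}, $D^2g$ is then locally square integrable away from $0$, and \eqref{bochner} extends to all such $\zeta$. Let $I_1>0$ and $I_2$ be the weighted integrals of $\abs{\nabla g}^2$ and $\abs{D^2g}^2$ over $F\cap\partial B_1$. For radial $\zeta$, \eqref{bochner} reads
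\[
I_2=(s-1)(2s+n-5)I_1.
\]
On the other hand $\abs{D^2g}\geq\abs{\partial_r\nabla g}$, so $I_2\geq(s-1)^2I_1$. Hence $(s-1)(s+n-4)\geq0$. This forces $s=1$, and then $D^2g=0$.

\step5 We have shown that no $\gamma_a$ lies in $(0,1)$. By \eqref{expand}, $r^{1-n}\int_{F\cap B_r(x_0)}\abs{\nabla g}^2$ is then nondecreasing for every Jacobi field and every $x_0$ in the spine. Let $x\in F\cap B_{1/4}$, let $x_0$ be its projection on the spine, and let $\rho:=\abs{x-x_0}$. The inductive hypothesis, a finite covering and scaling give
\[
\abs{\nabla g(x)}^2\leq C\rho^{1-n}\int_{F\cap B_{2\rho}(x_0)}\abs{\nabla g}^2\leq C\int_{F\cap B_{1/2}(x_0)}\abs{\nabla g}^2.
\]
This proves \eqref{lip} and closes the induction.

Finally, let $k=n$. Homogeneous Jacobi fields of degree one are linear on each sheet, by Step 4 if $n\geq4$, and because $g''=-g$ on the arcs if $n=3$. Apply Step 1 to the terms of \eqref{expand} with $\gamma_a=1$, and let $1+\gamma_0$ be the smallest exponent greater than $1$.
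\end{proof}

\subsection{Decay of the excess}

We return to the full simplex. For a $\Lambda$-minimizer $u$ in $B_1$ with excess $\mu$, define
\[
\sE(u,\Lambda):=\mu(B_1)+\norm{u-u^*}_{L^1(B_1)}^3+\Lambda^{1/2}.
\]

\begin{prop}\label{improve}
There are $\theta\in(0,1/4)$ and $\sE_*>0$ such that if $\sE(u,\Lambda)\leq\sE_*$, then for some $a\in B_{1/4}$ and $Q\in O(n)$,
\[
\sE\big(u(a+\theta Q\,\cdot),\theta\Lambda\big)\leq\tfrac12\sE(u,\Lambda).
\]
\end{prop}
\begin{proof}
Fix unit vectors $e_{ij}\in F_{ij}$ and $\kappa\in(0,1/2)$ with $B_\kappa(e_{ij})\subset S_i\cup F_{ij}\cup S_j$. Fix $\theta\leq\kappa/4$ with $\theta^{2\gamma_0}+\theta^{1/2}<1/2$. Suppose that the conclusion fails along a sequence with $\eta^2:=\sE(u,\Lambda)\to0$; necessarily $\eta>0$. We suppress the index, pass to subsequences freely, and allow constants to depend on the sequence. We have
\[
u\to u^*\text{ in }L^1(B_1),\qquad\mu(B_1)\leq\eta^2,\qquad\Lambda\leq\eta^4.
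\]
Let $F'$ be the union of the $F_I$ with $\abs I\geq3$, and let $N_\delta$ be its $\delta$-neighborhood. Covering by balls of radius comparable to $\delta$ and using \eqref{dens}, we have on compact subsets of $B_1$
\begin{equation}\label{tube}
\Hn(\Sigma\cap N_\delta)\leq C\delta,\qquad\int_{\Sigma\cap N_\delta}\abs\tau\leq C\eta\,\delta^{1/2}.
\end{equation}
Finally, set $h_{ij}(x):=(q_i-q_j)\cdot x$.

\step1 \emph{The limit on the sheets.} By Lemmas \ref{elim} and \ref{DG}, on each compact subset of $B_1\setminus F'$ the interface eventually consists of graphs
\[
\Sigma_{ij}=\{y+c_{ij}^{-1}f_{ij}(y)\nu_{ij}:\ y\in F_{ij}\},
\]
with $f_{ij}\to0$ and $\norm{\nabla f_{ij}}_{C^{1/4}}\leq C\eta$. On such a graph $h_{ij}=f_{ij}$. Hence there are constants $b_{ij}=-b_{ji}\to0$ and functions $g_{ij}=-g_{ji}$ such that, locally on $F_{ij}\cap B_1$,
\begin{equation}\label{limit}
(f_{ij}-b_{ij})/\eta\to g_{ij}\ \text{in }C^1,\qquad\tau/\eta\to-\nabla g_{ij}/c_{ij}\ \text{uniformly.}
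\end{equation}
By \eqref{mu}, $\frac12\int_{F\cap B_1}\abs{\nabla g}^2\leq1$. As $F_{ij}\cap B_1$ is convex, $g_{ij}\in H^1(F_{ij}\cap B_1)$.

\step2 \emph{After a translation, $g$ is a field.} Near a point of $F_{ijl}\cap B_1$, write $x=y+z$ with $y\in F_{ijl}$ and $z\in V_{ijl}$. (The variable $y$ is absent if $n=2$.) Let $\zeta(y)$ be a test function and let $\delta$ be small. For $y\in\operatorname{supp}\zeta$ and $\delta/2\leq r\leq\delta$, the circle $y+\{\abs z=r\}$ eventually crosses $\Sigma$ at exactly three points $x_{ij},x_{jl},x_{li}$. Up to orientation, the circulation of $\Phi$ around it is
\[
H(y,r):=h_{ij}(x_{ij})+h_{jl}(x_{jl})+h_{li}(x_{li}).
\]
Since $(q_i-q_j)\wedge\nu=(q_i-q_j)\wedge\tau$, we have $\abs{\operatorname{curl}\Phi}\leq C\abs\tau\,\Hn\llcorner\Sigma$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. Test the curl in the $z$ variables against $\zeta(y)\chi(\abs z/\delta)$. By \eqref{tube},
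\begin{equation}\label{stokes}
\Big|\iint\zeta(y)\,\delta^{-1}\chi'(r/\delta)\,H(y,r)\,dr\,dy\Big|\leq C_\zeta\,\eta\,\delta^{1/2}.
\end{equation}
For fixed $\delta$ and $\int\zeta=1$, this and \eqref{limit} give $b_{ij}+b_{jl}+b_{li}=O(\eta)$. Define $a\to0$ by $h_{i0}(a)=b_{i0}$ for $1\leq i\leq n$. Then $b_{ij}=h_{ij}(a)+O(\eta)$ for all pairs. From now on we replace $u$ by $u(a+\cdot)$. After adding constants to the $g_{ij}$, \eqref{limit} holds with $b_{ij}=0$. Now divide \eqref{stokes} by $\eta$, pass to the limit, and let $\delta\to0$. This gives \eqref{cocycle}.

\step3 \emph{$g$ is a Jacobi field.} For any matrix $\Pi$ and any $Y\in C_c^\infty(B_1;\R^n)$, integration by parts gives
\[
\int\dv Y\,d\big(\dv(\Pi\Phi)\big)=\int_\Sigma\nu\cdot\partial_{\Pi(q_i-q_j)}Y.
\]
Put $\mu_\Pi:=\abs{D\Phi}-\dv(\Pi\Phi)$, and $\xi:=c_{ij}\nu-\Pi(q_i-q_j)$ on $\Sigma_{ij}$. Subtracting the last identity from \eqref{first}, we obtain
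\begin{equation}\label{key}
\int\dv Y\,d\mu_\Pi-\int_\Sigma\nu\cdot\partial_\xi Y=O(\Lambda).
\end{equation}
For $\Pi=\mathrm{Id}$ we have $\mu_\Pi=\mu$ and $\xi=c_{ij}\tau$, so that $\int_\Sigma\tau\cdot\nabla\big((q_i-q_j)\cdot Y\big)=O(\eta^2)$. Divide by $\eta$ and pass to the limit, using \eqref{limit} outside $N_\delta$ and \eqref{tube} inside. By Lemma \ref{jacobi}(i), $g$ is a Jacobi field.

\step4 \emph{The height does not concentrate on $F'$.} Given $\lambda>0$, call $x\in\Sigma\cap B_{1/2}$ \emph{good} if $\abs{\tau(x)}\leq\lambda$ and $\mu(B_r(x))\leq\lambda r^{n-1}$ for all $r\leq1/5$. Let $\Sigma^g$ be the set of good points and $\Sigma^b:=(\Sigma\cap B_{1/2})\setminus\Sigma^g$. Chebyshev's inequality, Vitali's lemma and \eqref{dens} give
\begin{equation}\label{bad}
\Hn(\Sigma^b)\leq C_\lambda\eta^2.
\end{equation}
Let $0<\delta_2<\min_i\abs{S_i\cap B_1}$. We claim that if $\lambda$ is small in terms of $\delta_2$, then every good $x\in\Sigma_{ij}$ satisfies
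\begin{equation}\label{conecond}
\vartheta(r):=r^{-n}\abs{B_r(x)\cap(x+S_i)\setminus G_i}<\delta_2\quad\text{for }r\leq1/5,
\end{equation}
and likewise for $j$. Indeed, $\vartheta(0+)\leq C\lambda$ because $x\in\partial^*G_i$ and $\abs{\tau(x)}\leq\lambda$. If the claim failed along a sequence $\lambda\to0$, we could rescale the first ball with $\vartheta(r)=\delta_2$ to $B_1$. By \eqref{dens} we would obtain in the limit a partition of $B_1$ with zero excess, with $\vartheta\leq\delta_2$ on $(0,1]$ and $\vartheta(1)=\delta_2$. Its phase $G_i$ has positive measure in every ball about $0$. By \eqref{mono}, $G_i$ then contains almost all of $S_i\cap B_1$. So $\vartheta(1)=0$, a contradiction.

Since $u\to u^*$, \eqref{conecond} shows that good points of $\Sigma_{ij}$ can accumulate only on $\overline{S_i}\cap\overline{S_j}=\overline{F_{ij}}$.

Fix $\delta_2$, and then $\lambda$, so small that by \eqref{conecond} Lemma \ref{DG} applies in $B_{\kappa r}(x+re_{ij})$ for every good $x\in\Sigma_{ij}$ and every $r\leq1/10$. Let $x(r)$ be the point of the resulting graph over $x+re_{ij}$. The graphs for nearby $r$ agree, and $x(r)\to x$ as $r\to0$. So for $\rho\leq1/10$,
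\[
\abs{h_{ij}(x)-h_{ij}(x(\rho))}\leq C\int_0^\rho\big(r^{1-n}\mu(B_{2r}(x))+\Lambda\big)^{1/2}dr.
\]
Fubini's theorem and \eqref{dens} give $\int_{\Sigma\cap B_{1/2}}\mu(B_{2r}(x))\leq Cr^{n-1}\eta^2$. By Minkowski's integral inequality, the right side above has norm at most $C\rho\eta$ in $L^2(\Sigma^g)$. For fixed $\rho$, the points $x(\rho)$ eventually lie in a fixed compact subset of $B_1\setminus F'$, because $\overline{F_{ij}}+B_{\kappa\rho}(\rho e_{ij})\subset S_i\cup F_{ij}\cup S_j$. Hence $\abs{h_{ij}(x(\rho))}\leq C_\rho\eta$ by \eqref{limit}. With \eqref{tube} we get
\[
\limsup\ \eta^{-2}\int_{\Sigma^g\cap N_\delta}h_{ij}^2\leq C\rho^2+C_\rho\delta.
\]
The left side therefore tends to $0$ with $\delta$. Combining this with \eqref{limit}, \eqref{bad} and the Cauchy-Schwarz inequality, we find for $\zeta\in C_c^\infty(B_{1/2})$ that
\begin{equation}\label{cross}
\eta^{-2}\int_{\Sigma^g}h_{ij}\,\tau\cdot\nabla\zeta\ \to\ -\int_Fg\,\nabla g\cdot\nabla\zeta=\int_F\zeta\abs{\nabla g}^2.
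\end{equation}
The last equality is the Jacobi equation tested with $\zeta g$.

\step5 \emph{The excess does not concentrate on $F'$.} Let $\bar\mu$ and $\hat\mu$ be the weak limits in $B_{1/2}$ of $\eta^{-2}\mu$ and $\eta^{-2}(\mu+\Hn\llcorner\Sigma^b)$. Both are finite measures. We show that $\bar\mu(F')=0$.

Fix $I$ with $\abs I\geq3$. Fix a ball $B\Subset B_{1/2}$, centered on $F_I$, whose closure meets $\overline{S_i}$ only for $i\in I$. By Step 4, every good point in $B$ eventually belongs to some $\Sigma_{ij}$ with $i,j\in I$. Let $\Pi$ be the orthogonal projection onto $V_I$, and let $z:=\Pi x$.

The density of $\mu_\Pi$ on $\Sigma_{ij}$ is $c_{ij}-\nu\cdot\Pi(q_i-q_j)$. If $i,j\in I$, it equals the density of $\mu$. Otherwise $q_i-q_j\notin V_I$ by affine independence, and the density is at least $c_{ij}-\abs{\Pi(q_i-q_j)}>0$. Consequently, in $B$,
\[
C^{-1}\mu\leq\mu_\Pi\leq\mu+C\,\Hn\llcorner\Sigma^b.
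\]
Take $Y=\zeta z$ in \eqref{key}, with $0\leq\zeta\in C_c^\infty(B)$. Then
\[
\dv Y=(\abs I-1)\zeta+z\cdot\nabla\zeta,\qquad\nu\cdot\partial_\xi Y=\zeta\,\nu\cdot\Pi\xi+(\xi\cdot\nabla\zeta)(\nu\cdot z).
\]
The quantity $\nu\cdot\Pi\xi=c_{ij}\abs{\Pi\nu}^2-\nu\cdot\Pi(q_i-q_j)$ is at most the density of $\mu_\Pi$. Hence
\[
(\abs I-2)\int\zeta\,d\mu_\Pi\leq\int\abs z\abs{\nabla\zeta}\,d\mu_\Pi+\int_\Sigma(\xi\cdot\nabla\zeta)(\nu\cdot z)+O(\Lambda).
\]
On $\Sigma^b$ the last integrand is at most $C\abs z\abs{\nabla\zeta}$. On $\Sigma^g$ we have $\xi=c_{ij}\tau$ and $\nu\cdot z=h_{ij}/c_{ij}+\tau\cdot z$, so the integrand is $h_{ij}\,\tau\cdot\nabla\zeta+O(\abs\tau^2\abs z\abs{\nabla\zeta})$. Divide by $\eta^2$ and use \eqref{cross}:
\[
C^{-1}\int\zeta\,d\bar\mu\leq C\int\abs z\abs{\nabla\zeta}\,d\hat\mu+\int_F\zeta\abs{\nabla g}^2,
\]
with $C$ independent of $\zeta$. Now choose $\zeta=\zeta_0\,\chi(\abs z/\delta)$ with $0\leq\zeta_0\in C_c^\infty(B)$. As $\delta\to0$, the function $\abs z\abs{\nabla\zeta}$ stays bounded and tends to zero at every point. By dominated convergence the right side tends to zero. Thus $\bar\mu(F_I\cap B)=0$.

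\step6 \emph{Conclusion.} Let $A$ be given by Proposition \ref{linear}, and put $Q:=e^{-\eta A}$. By \eqref{limit},
\[
(\nu-Q\nu_{ij})/\eta\to-\big(\nabla g_{ij}-A(q_i-q_j)\big)/c_{ij}
\]
locally uniformly away from $F'$. By Step 5 and \eqref{tube}, the neighborhoods $N_\delta$ contribute nothing in the limit. So the excess of $u(\theta Q\,\cdot)$ in $B_1$ is
\[
\theta^{1-n}\int_{\Sigma\cap B_\theta}\tfrac12c_{ij}\abs{\nu-Q\nu_{ij}}^2\leq\big(\theta^{2\gamma_0}+o(1)\big)\eta^2.
\]

It remains to estimate the $L^1$ distance. By \eqref{mono}, the set of $x\in G_i\cap B_\theta$ with $x+e_{ij}/2\notin G_i$ has measure at most $C\int_{\Sigma\cap B_{3/4}}\abs\tau\leq C\eta$. In $B_{\kappa/4}(e_{ij}/2)$ we have $G_i\subset\{h_{ij}\geq-C\eta\}$ by \eqref{limit}. Since $h_{ij}(x+e_{ij}/2)=h_{ij}(x)$, it follows that $\abs{G_i\cap B_\theta\cap\{h_{ij}<0\}}\leq C\eta$. Summing over $i$ and $j$ gives $\norm{u-u^*}_{L^1(B_\theta)}\leq C\eta$. By \eqref{cones}, $\norm{u(\theta Q\,\cdot)-u^*}^3_{L^1(B_1)}=O(\eta^3)$. Altogether
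\[
\sE\big(u(\theta Q\,\cdot),\theta\Lambda\big)\leq\big(\theta^{2\gamma_0}+\theta^{1/2}+o(1)\big)\eta^2,
\]
which is eventually less than $\eta^2/2$. Undoing the translation of Step 2, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vertex}]
After an orthogonal change of variables, $\norm{u-u^*}_{L^1(B_1)}\leq\delta$. By Proposition \ref{compact} and \eqref{mu}, the number $\sE_0:=\sE(u(\cdot/2),\Lambda/2)$ is as small as we please when $\delta$ is small. Put $r_l:=\theta^l/2$, $a_0:=0$ and $Q_0:=\mathrm{Id}$. Iterating Proposition \ref{improve}, we obtain $a_l$ and $Q_l$ such that the balls $B_{r_l}(a_l)$ are nested and
\[
\sE\big(u(a_l+r_lQ_l\,\cdot),r_l\Lambda\big)\leq2^{-l}\sE_0.
\]
Comparing two consecutive junctions in the smaller ball by means of \eqref{cones}, we find
\[
r_l^{-1}\abs{a_{l+1}-a_l}+\abs{Q_{l+1}-Q_l}\leq C(2^{-l}\sE_0)^{1/3}.
\]
So $a_l\to a$ and $Q_l\to Q$, with the same kind of bound for $r_l^{-1}\abs{a-a_l}+\abs{Q-Q_l}$. In particular $\abs a\leq C\sE_0^{1/3}$ and $B_{r_l/2}(a)\subset B_{r_l}(a_l)$. Define $\gamma$ by $\theta^\gamma=2^{-1/3}$. For $r_{l+1}/2<r\leq r_l/2$, one more use of \eqref{cones} gives
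\[
\norm{u(a+r\,\cdot)-u^*_{0,Q}}_{L^1(B_1)}\leq C(2^{-l}\sE_0)^{1/3}\leq C\sE_0^{1/3}r^\gamma.
\]
It remains to take $\delta$ so small that $C\sE_0^{1/3}<\sigma$.
\end{proof}

\end{document}
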